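# Sampling and connectivity in random constraint satisfaction problems up to the exact reconstruction threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cavity method predicts that below the tree reconstruction threshold, the solutions of a random constraint satisfaction problem form one cluster and can be sampled by local dynamics. We prove three forms of this prediction for a class of symmetric models, up to the exact threshold and with no assumption that the arity or the alphabet is large. First, the Gibbs measure can be sampled in polynomial time. Second, when all weights are positive, simulated annealing with single-site Glauber updates is such a sampler. Third, for graph colouring, hypergraph colouring and NAE-SAT, almost all solutions are connected by moves of bounded size. The main tool is a cavity recursion for the equilibrium autocorrelations of a Markov chain.

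## 1. Introduction

Achlioptas and Molloy [2], and independently Ibrahimi, Kanoria, Kraning and Montanari [12], showed that the solutions of a random linear system over GF(2) form one well-connected cluster until the 2-core appears. For linear systems that point is the *reconstruction threshold*. The same threshold is predicted to mark the end of the single-cluster phase, and of fast equilibration, in general [14, 16]. We prove the positive half of this prediction for symmetric models, without using any algebraic structure.

### 1.1 Models

Fix $q,k\ge2$ and a finitely supported distribution on functions $\psi:[q]^k\to[0,\infty)$ that is invariant under permuting the arguments. A *constraint* $e$ is such a function $\psi_e$ applied to an ordered tuple of $k$ distinct variables from $[n]$. It is *satisfied* when $\psi_e>0$.

The random instance $G$ is a Poisson process of constraints. Its intensity $\Lambda$ gives each tuple mass $d/(kn^{k-1})$, with $\psi_e$ drawn from the given distribution. Thus the mean degree tends to $d$. For an instance $H$ put
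$$w_H(\sigma)=q^{-n}\prod_{e\in H}\psi_e(\sigma),\qquad Z_H=\sum_{\sigma\in[q]^n}w_H(\sigma),\qquad \mu_H=w_H/Z_H .$$

Write $\operatorname{avg}$ for a uniform average. Fix $\chi:[q]\to\mathbb R^{q-1}$ with $\operatorname{avg}\chi=0$ and $\operatorname{avg}\chi\chi^{\mathsf T}=I$. Let $B_{ij}=\operatorname{avg}_x\psi(x)\chi(x_i)\chi(x_j)^{\mathsf T}$. We assume:

- **(A1)** For all $\psi,i,a$, the average of $\psi$ over $\{x:x_i=a\}$ is $1$.
- **(A2)** $\mathbb E\sum_x\psi(x)\prod_i\nu(x_i)\le1$ for every distribution $\nu$ on $[q]$.
- **(A3)** For some $\kappa,\theta\ge0$, we have $\mathbb EB_{12}=-\kappa I$ and $\mathbb EB_{12}^{\mathsf T}B_{12}=\theta^2I$. If $k\ge3$, also $\mathbb EB_{12}^{\mathsf T}B_{13}=\kappa^2I$.
- **(A4)** If two constraints share exactly one variable $u$, any values prescribed at two variables other than $u$ extend to an assignment satisfying both.

Conditions (A1) and (A2) are versions of the usual symmetry and balance conditions [7]. For connectivity we also need:

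- **(A5)** For all $\psi,i,a,b$, some assignment to the other $k-1$ arguments satisfies $\psi$ both with $x_i=a$ and with $x_i=b$.

The class contains the following models.

1. *Graph and hypergraph colouring, and the antiferromagnetic Potts model:* $\psi\propto1-a\mathbf 1\{x_1=\dots=x_k\}$ with $0<a\le1$. Here $B_{12}=-\kappa I$, and (A2) follows from convexity. All five conditions hold, except for proper 2-colouring of graphs.
2. *NAE-$k$-SAT with $k\ge3$, and the $\pm J$ Viana–Bray spin glass.* Here $\mathbb E\psi\equiv1$ and $\kappa=0$. All five conditions hold.
3. *XORSAT, Max-XORSAT and Max-LINSAT with $k\ge3$:* $\psi\propto f(x_1+\dots+x_k+c)$ with $c$ uniform in $\mathbb Z_q$. Here $\mathbb E\psi\equiv1$ and $B_{12}=0$. Conditions (A1)–(A4) hold.

In the *broadcast tree*, the root has a uniform spin and each variable has Poisson$(d)$ child constraints. Given the parent's spin $a$, the $k-1$ children of a constraint receive spins $x$ with probability $q^{1-k}\psi(a,x)$. Let $F_\ell$ be the conditional mean of $\chi(\text{root spin})$ given the first $\ell$ generations of the tree and the spins of generation $\ell$. The reconstruction threshold is
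$$d_{\rm rec}=\sup\{d:\ \mathbb E|F_\ell|\to0\}.$$

### 1.2 Results

Assume (A1)–(A4), and fix $d<d_{\rm rec}$ and $K>0$. "Whp" means with probability $1-o(1)$.

**Theorem 1 (sampling).** *Suppose the weights are rational. There is a randomized polynomial-time algorithm such that whp $G$ is satisfiable and the output on $G$ is within total variation distance $n^{-K}$ of $\mu_G$.*

**Theorem 2 (simulated annealing).** *Suppose all weights are positive, and let $\mu_t$ be the Gibbs measure of $G$ with weights $1-t+t\psi_e$. Start from a uniform assignment and, for $i=1,\dots,n$, run $n^C$ steps of single-site Glauber dynamics for $\mu_{i/n}$. For a large enough constant $C$, whp the law of the output is within total variation distance $n^{-K}$ of $\mu_G$.*

When the weights take two values, as in Max-XORSAT or the Potts model, this is an ordinary cooling schedule.

Two solutions are *$b$-connected* if they are joined by a sequence of solutions in which each step changes at most $b$ variables.

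**Theorem 3 (one cluster).** *Suppose (A5) also holds. There is a constant $b$, independent of $n$, such that whp one $b$-connected class of solutions has $\mu_G$-measure $1-o(1)$.*

Condition (A5) cannot be dropped, since XORSAT needs moves of size $\Omega(\log n/\log\log n)$ [2].

For example, Theorems 1 and 3 apply to $q$-colourings of $G(n,d/n)$ for every $q\ge3$ and every $d<d_{\rm rec}(q)$. Sly [20] proved $d_{\rm rec}(q)\ge q(\log q+\log\log q+1-\log2-o(1))$, and the three-state threshold announced in [19] gives $d_{\rm rec}(3)=4$. By [9], Theorem 2 covers the Viana–Bray model whenever $d\tanh^2\beta<1$. Our proofs do not use these values.

### 1.3 Previous work

**Sampling.** Galanis and Zhang [10] sample colourings of $G(n,d/n)$ when $d$ is sufficiently large and $q\ge d/\log d$. They outline an extension to NAE-$k$-SAT up to reconstruction for sufficiently large $k$. Their analysis uses the very fast tree decay available for large parameters. Efthymiou [8] earlier treated general symmetric models at lower densities. See also [5] on the antiferromagnetic Ising model up to the Kesten–Stigum bound. Theorem 1 needs only non-reconstruction, so it reaches the exact threshold for every $q$ and $k$.

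**Annealing.** Jordan, Nguyen and Zhou [13] ask whether Glauber dynamics samples Max-LINSAT throughout the non-reconstruction regime. Augustino et al. [4] conjecture that efficient classical sampling is possible there on regular instances. Theorem 2 proves an annealed version of this for Erdős–Rényi instances.

**Connectivity.** Anastos, Frieze and Pegden [3] proved that colourings have a giant component under single-vertex moves when $d$ is large and $q\ge cd/\log d$ with $c>3/2$. Wang, Yin, Yu and Zhang [22] proved single-variable connectivity for $k$-SAT with $k$ large, up to the asymptotic location of its reconstruction threshold. Theorem 3 reaches the exact threshold for each fixed model in our class. For colourings with $q$ large, its range is optimal up to an additive $O(q)$, by Molloy's freezing theorem [17].

We do not treat $k$-SAT, which violates (A1), or regular instances. We prove no converse above $d_{\rm rec}$. Our polynomial exponents depend on the model, $d$ and $K$, and are not optimized.

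### 1.4 Method

To insert a constraint into a sample, as in [8, 10], a Markov chain need not mix. It only has to forget, in equilibrium, whether that constraint was satisfied. We prove this by a cavity recursion for autocorrelations. Removing one variable contracts the autocorrelation by a constant factor and multiplies the time scale by a constant, so $O(\log n)$ steps give any polynomial accuracy in polynomial time. Non-reconstruction controls the nonlinear terms.

The recursion is modelled on the static cavity method [21]. The use of relaxation without mixing is in the spirit of [11, 15].

For connectivity, we generate an instance with two planted solutions by a process that is stable under small changes of its random input. We exchange the roles of the two solutions gradually, and then repair the resulting path of near-solutions. Planting follows [1]. Local updates and repairs are also combined in [22].

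## 2. Notation and random graph facts

The letter $C$ denotes constants independent of $n$. A quantity is *negligible* if it is smaller than every fixed power of $n$. Put
$$\bar d=(k-1)d,\qquad\lambda=\bar d\theta^2 .$$
Since $\mathbb E\operatorname{avg}\psi\,|\sum_i\chi(x_i)|^2\ge0$, we have $(k-1)\kappa\le1$.

Write $w(f)=\sum_\sigma w(\sigma)f(\sigma)$. Let $\mathsf P_A$ denote conditional expectation under the Gibbs measure given the spins outside $A$. The instance $G[V]$ keeps the constraints contained in $V$; the other variables remain as isolated variables. We always have $|V|\ge n-\log^2n$. By (A2), integrating over constraints in $V$,
$$\int(\psi_e(\sigma)-1)\,d\Lambda\le C,\qquad\text{so}\qquad\mathbb E\,w_{G[V]}(\sigma)\le Cq^{-n}.\tag{1}$$
We use the Mecke formula $\mathbb E\sum_{e\in G}f(e,G-e)=\int\mathbb Ef(e,G)\,\Lambda(de)$.

Give the constraints independent uniform arrival times in $[0,1]$, and let $G_t$ contain those that have arrived by time $t$. A *weakening* of the model either replaces $d$ by $td$ or, when the weights are positive, replaces $\psi$ by $1-t+t\psi$. Weakenings preserve (A1)–(A4) and do not increase $\lambda$. All estimates in Sections 3 and 5 hold uniformly over weakenings. The only point that needs an argument is covered in Lemma 5.

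Two variables are adjacent if they share a constraint, and $N_r(X)$ is the set of variables within distance $r$ of $X$. The *$r$-ball* of $v$ has *interior* $N_{r-1}(v)$. It consists of $v$, the constraints meeting the interior, and their variables. Trees, cycles, nodes and edges refer to the bipartite factor graph.

**Lemma 4.** *For a Poisson instance of intensity at most $C\Lambda$, there is $C_0$ such that whp:*

*(a) every subgraph with $a<n$ nodes has fewer than $a+C_0a/\log(n/a)$ edges;*

*(b) every path with at most $\log n$ nodes has total degree at most $C_0\log n$.*

*Proof.* The expected number of subgraphs with $a$ nodes and $a+b$ edges is at most
$$\sum_{a_1+a_2=a}C^a\frac{n^{a_1}n^{a_2}}{a_1!\,a_2!}\Big(\frac an\Big)^{a+b}\le C^a\Big(\frac an\Big)^b .$$
For $b=\lceil C_0a/\log(n/a)\rceil$ this is at most $(Ce^{-C_0/2})^a(a/n)^{1/2}$, which sums to $o(1)$ when $C_0$ is large.

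The expected number of paths with $\ell$ nodes is at most $nC^\ell$. Given a path, the number of other constraints meeting it is dominated by a Poisson variable of mean $O(\ell)$. A Chernoff bound and a union bound give (b). ∎

Let $L=\lfloor\gamma\log n\rfloor$ for a small constant $\gamma>0$. Call an instance *tame* if:

- it satisfies Lemma 4(b);
- every $2L$-ball has at most $n^{0.1}$ variables and at most one cycle;
- at most $n^{0.2}$ variables have a cycle in their $L$-ball.

Deleting constraints preserves tameness.

For small $\gamma$, $G$ is tame whp. The number of paths of length $\ell$ from a node is at most the largest product of degrees along such a path. For $\ell\le4L$ this is at most $(C_0\log n/\ell)^\ell\le n^{0.05}$. Two cycles in one ball would give a subgraph with $O(L)$ nodes and more edges than nodes, contradicting Lemma 4(a). Finally, the expected number of cycles of length at most $4L+1$ is at most $C^L\le n^{0.05}$.

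Lemma 4(a) also gives the following fact whp, for each fixed $C'$.

**(★)** *In any subinstance of $G$, a breadth-first search to depth $2L+2$ from at most $C'\log n$ variables meets $O(\log n)$ non-forest edges.*

Indeed, take $m=\lceil2C'\log n\rceil$ such edges together with their paths to the roots. They would form a subgraph with $a\le10mL$ nodes and at least $a+m/2$ edges. This is impossible once $\gamma$ is small in terms of $C_0$.

## 3. Consequences of non-reconstruction

High moments of $F_\ell$ were used for colourings with many colours in [10]. The next lemma derives them from non-reconstruction alone.

**Lemma 5.** *We have $\lambda<1$. There is $\alpha<1$ such that $\mathbb E|F_\ell|^j\le C_j\alpha^{j\ell}$ for every even $j$.*

*Proof.* The tree of mean $td$ is obtained by pruning the tree of mean $d$. Broadcasting with $1-t+t\psi$ amounts to using each constraint with probability $t$ and otherwise giving its children fresh uniform spins. Revealing which constraints were used gives the pruned tree. By Jensen's inequality, weakening does not increase any moment of $|F_\ell|$. In particular, non-reconstruction holds at every degree below $d_{\rm rec}$.

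Let $m_j=\mathbb E|F_\ell|^j$. Index the $\Delta$ children of the root by $p$, and let $B_p$ be the matrix linking the root to child $p$. Give the children independent copies $F_p$ of $F_\ell$. These are bounded and have mean zero.

By Bayes' rule, $\mathbb E\varphi(F_{\ell+1})=\mathbb E[z\,\varphi(F')]$. Here $z$ and $zF'$ are the uniform averages of $1$ and $\chi(x_{\rm root})$ against the weight $\prod_e\psi_e\prod_p(1+\langle F_p,\chi(x_p)\rangle)$. We set $F'=0$ if $z=0$. Expanding, and using (A1) and the boundedness of $F'$, gives
$$|z-1|\le Q,\qquad|F'-Y|\le Q,\qquad\text{where }Y=\sum_pB_pF_p,\quad Q=C^{\Delta+1}\sum_{p\ne p'}|F_p||F_{p'}| .$$
By independence, $\mathbb EQ^j$, $\mathbb EQ^{j+1}$ and $\mathbb EQ|Y|^j$ are $O(m_1m_j)$, and $\mathbb EQ|Y|=O(m_1m_2)$. Since $\mathbb E|Y|^2=\lambda m_2$ and $m_1\to0$,
$$m_2(\ell+1)=(\lambda+o(1))\,m_2(\ell).$$
If $\theta>0$, a single spin at depth $\ell$ is correlated with the root, so $m_2(\ell)>0$ for all $\ell$. Hence $\lambda\le1$. Applying this at a degree between $d$ and $d_{\rm rec}$ gives $\lambda<1$.

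Let $M$ be the doubly stochastic transition matrix between two arguments of $\psi$. By (A4), $MM^{\mathsf T}$ has positive entries. Therefore $b_0=\max_\psi\|B_{12}\|<1$. Choose $\alpha$ with $\max(\sqrt\lambda,b_0)<\alpha<1$. The case $j=2$ follows.

For even $j\ge4$ use induction, and expand $\mathbb E\langle Y,Y\rangle^{j/2}$. Terms in which some child appears exactly once vanish. Terms involving only one child contribute at most $\lambda b_0^{j-2}m_j$. The rest are bounded by products of moments of orders at most $j-2$ and total order $j$, so they contribute $O(\alpha^{j\ell})$. Thus, for any $\delta>0$,
$$m_j(\ell+1)\le\big((1+\delta)\lambda b_0^{j-2}+o(1)\big)m_j(\ell)+O(\alpha^{j\ell}).$$
Since $\lambda b_0^{j-2}<\alpha^j$, the claim follows. ∎

Fix $0<c<\min(0.01,\gamma\log(1/\alpha))$ and put $\varepsilon=n^{-c}$. A solution $\sigma$ of $H$ is *quiet* if, for every $v$ whose $L$-ball is a tree, the conditional mean of $\chi(\sigma_v)$ given the spins outside the ball's interior has norm at most $\varepsilon$. Let $\eta_H$ be the total $w_H$-weight of the solutions that are not quiet.

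**Lemma 6.** *For $H=G[V]$, the quantity $\mathbb E[\eta_H;\,H\text{ tame}]$ is negligible.*

*Proof.* Weighting the law of $H$ by $w_H(\sigma)$ turns it into a Poisson process of intensity $\psi_e(\sigma)\Lambda$. By (1), it suffices to bound the probability that $H$ is tame and $\sigma$ is not quiet in this planted model, with $\sigma$ uniform.

Outside an event of negligible probability, all spin frequencies are within $n^{-0.4}$ of $1/q$. Explore a ball one variable at a time. At each step, the numbers of constraints of each type (weight function and spins) leading to unseen variables are independent Poisson variables. Their means are $1+O(n^{-0.4})$ times those in the broadcast tree.

Hence each spin-labelled tree with at most $n^{0.1}$ variables has at most $1+o(1)$ times its broadcast probability. A union bound leaves $2n\,\mathbb P(|F_L|>\varepsilon)\le2nC_j(\alpha^L/\varepsilon)^j$, for every even $j$. ∎

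A *port* of a variable $u$ is a pair $p=(e,v_p)$ with $u\in e$ and $v_p\in e\setminus\{u\}$.

**Lemma 7.** *Let $H$ be tame. Let $H'$ be $H$ without the constraints at $u$, and let $W$ be the product of their weights. There is a set $A$ with $u\in A\subseteq N_L(u)$ such that, for every $\sigma$ quiet for $H'$,*
$$z(\sigma):=\mu_{H'}(W\mid\text{spins outside }A)\in[1/C,\,C].$$
*Moreover $z(\sigma)=1+o(1)$, unless two ports of $u$ are within distance $2L$ in $H'$.*

*Proof.* Call a port *clean* if its $L$-ball in $H'$ is a tree disjoint from the balls of the other ports. Each intersecting pair of balls, and each ball that is not a tree, produces a cycle in the $2L$-ball of $u$. There is at most one such cycle. So at most two ports are unclean, and at most one is unclean if the balls are disjoint.

Let $A$ consist of $u$ and the interiors of the clean balls. Given the spins outside $A$, the spins of $u$ and the clean ports are independent. Each is uniform up to a factor $1+O(\varepsilon)$, and there are $O(\log n)$ of them. Hence $z=(1+o(1))z_0$, where $z_0$ is the uniform average of $W$ over these spins.

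With at most one unclean port, (A1) gives $z_0=1$. With two, (A1) averages out all but at most two constraints, and (A4) bounds $z_0$ away from zero. ∎

**Lemma 8.** *Let $H$ be tame with $Z_H>0$. Fix $v_0$. Choose $v_1,\dots,v_j$ successively at random, where $j\le\log^2n$ and each takes any given value with conditional probability at most $2/n$. With $A=N_L(\{v_1,\dots,v_j\})$,*
$$\mathbb E_{v_1,\dots,v_j}\,\mu_H\Big(\Big|\mathsf P_A\bigotimes_{i=0}^j\chi(\sigma_{v_i})\Big|^2\Big)\le q(2\varepsilon^2)^j+q^{j+1}\eta_H/Z_H .$$

*Proof.* Call $i\ge1$ bad if the $L$-ball of $v_i$ has a cycle, or if $v_i$ is within distance $2L$ of one of $v_0,\dots,v_{i-1}$. This has conditional probability at most $n^{-1/2}$.

If $m$ indices are bad, at least $j-2m$ of the balls are disjoint trees that contain no other $v_i$. By Jensen's inequality we may replace $A$ by the union of their interiors. For quiet $\sigma$ the squared norm is then at most $\varepsilon^{2(j-2m)}q^{2m+1}$. Finally, $\mathbb E(q^2\varepsilon^{-4})^m\le(1+n^{-1/2}q^2\varepsilon^{-4})^j\le2^j$. ∎

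## 4. The partition function

For assignments $\sigma,\tau$, let $x$, $y$ and $Q$ be the averages over $v$ of $\chi(\sigma_v)$, $\chi(\tau_v)$ and $\chi(\sigma_v)\chi(\tau_v)^{\mathsf T}$. Put $\omega^2=|x|^2+|y|^2+\|Q\|_F^2$. This is the chi-squared distance of their joint empirical distribution from uniform.

By (A1), the expansion of $\psi-1$ in the basis $\chi$ starts with the terms $\chi(x_i)^{\mathsf T}B_{ij}\chi(x_j)$. Also $\mathbb E\operatorname{tr}(B_{12}^{\mathsf T}QB_{12}Q^{\mathsf T})\le\theta^2\|Q\|_F^2$, by Cauchy–Schwarz. Hence
$$\int(\psi_e(\sigma)-1)(\psi_e(\tau)-1)\,d\Lambda\le n(\lambda\omega^2/2+C\omega^3)+C.\tag{2}$$
By (1), the quantity $\mathcal L_t(\sigma,\tau)=q^{2n}\mathbb E[w_{G_t}(\sigma)w_{G_t}(\tau)]$ is at most $C$ times the exponential of the right side of (2).

For uniform $\sigma,\tau$, Stirling's formula bounds the probability of each empirical distribution near uniform by $Cn^{-(q^2-1)/2}e^{-n(\omega^2/2-C\omega^3)}$. Since $\lambda<1$, there are $c_1,\omega_0>0$ with
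$$\operatorname{avg}_{\sigma,\tau}\big[(1+\mathcal L_t)^{1+c_1}e^{c_1n\omega^2};\ \omega\le\omega_0\big]\le C.\tag{3}$$

Write $\langle\cdot\rangle$ for expectation under $\mu_H\otimes\mu_H$. The $2j$-th moment of any coordinate of $(x,y,Q)$ is at most $C_j$ times the average of $|\mu_H(\bigotimes_{i=1}^{2j}\chi(\sigma_{v_i}))|$ over uniform $v_1,\dots,v_{2j}$. Lemma 8 with a large fixed $j$ therefore gives, for tame $H$,
$$\langle\mathbf 1\{\omega>\omega_0\}\rangle\le n^{-2}+C(\eta_H/Z_H)^{1/2}.\tag{4}$$

For a small constant $c_0>0$, call the arrival of $e$ at the current instance $H$ a *drop* if $\mu_H(\psi_e)<c_0$.

**Lemma 9.** *(a) For each fixed $M$, the probability of a drop with $H+e$ tame and $Z_H\ge n^{-M}$ is negligible.*

*(b) For fixed $\delta\in(0,1)$, we have $\mathbb P(\min_tZ_{G_t}<\delta)\le C/\log(1/\delta)+o(1)$, with $C$ independent of $\delta$.*

*Proof.* (a) Apply Lemma 7 at some $u\in e$, to both $H$ and $H+e$. The instance $H'$ is the same in both cases, and $W\le n^C$. So
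$$Z_{H+e}\ge(Z_{H'}-\eta_{H'})/C,\qquad Z_H\le C(Z_{H'}-\eta_{H'})+n^C\eta_{H'}.$$
For small $c_0$, a drop forces $n^C\eta_{H'}\ge Z_H/2$. Now use the Mecke formula, Lemma 6 and Markov's inequality.

(b) Stop the process when it ceases to be tame, when $Z<\delta$, or just before a drop. Let $U(Z)=\log(1+1/Z)$ and $y_e=\mu_H(\psi_e)-1$. An arrival increases $U$ by at most $-y_e/(1+Z)+Cy_e^2$. This also holds for a drop, where the stopped process does not move.

By (A1) and (2), both $|\int y_e\,d\Lambda|$ and $\int y_e^2\,d\Lambda$ are at most $C(1+n\langle\omega^2\rangle)$. This bounds the drift of $U$.

Put $X=Z^2\langle e^{c_1n\omega^2};\omega\le\omega_0\rangle$, so that $\mathbb EX\le C$ by (3). Jensen's inequality gives
$$c_1n\langle\omega^2;\omega\le\omega_0\rangle\le\log(1+X/Z^2)\le X+2U(Z).$$
By (4) and Lemma 6, the event $\omega>\omega_0$ contributes $o(1)$ to the expected drift. Thus $\frac d{dt}\mathbb EU\le C(1+\mathbb EU)$ for the stopped process, and $\mathbb EU\le C$ at time $1$. Markov's inequality and (a) finish the proof. ∎

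## 5. A cavity recursion for autocorrelations

Let $\pi$ be a distribution on sets $D$ of variables. The chain $\mathsf P_\pi=\sum_D\pi(D)\mathsf P_{N_L(D)}$ resamples the $L$-neighbourhood of a random $D$. For vector-valued functions on an instance $H$, with $w=w_H$, put
$$\mathcal E(g,g')=w\langle g,(I-\mathsf P_\pi)g'\rangle,\qquad\mathcal E(g)=\mathcal E(g,g)=\sum_D\pi(D)\,w|g-\mathsf P_{N_L(D)}g|^2 .$$
The Markov operator $\mathsf R=(I+T(I-\mathsf P_\pi))^{-1}$ runs the chain for a geometric number of steps with mean $T$. Given $f$, put
$$\tilde f=f-\mu_H(f),\qquad h=\mathsf R\tilde f,\qquad\Phi(f)=w\langle\tilde f,h\rangle .$$
Thus $\Phi(f)/Z_H$ is an equilibrium autocorrelation. We have $|h|\le\max|\tilde f|$ and, for every $g$,
$$w\langle\tilde f,g\rangle=w\langle h,g\rangle+T\mathcal E(h,g),\qquad\Phi(f)=w|h|^2+T\mathcal E(h).\tag{5}$$
If $Z_H=0$, set $h=0$ and $\Phi=0$.

**Proposition 10.** *Fix $K'$. There is $T=n^{O(1)}$ and a polynomial-time procedure that, given an instance and $k$ variables, samples a set $D$. On tame instances $|D|=O(\log n)$. If $\pi$ is the law of $D$, then for every fixed function $\varphi$ of those $k$ spins with $|\varphi|\le1$,*
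$$\mathbb E[\Phi(\varphi);\ G\text{ tame}]\le Cn^{-K'}.$$

The rest of this section proves the proposition.

### 5.1 Observables and blocks

Put $\lambda_1=\max(\lambda,1/2)$ and fix $\rho\in(\lambda_1,1)$. Choose $s_*=O(\log n)$ with $\rho^{s_*}\le n^{-K'}$, and a constant $J\ge k$ with $(2\varepsilon)^J\le\rho^{s_*}$. Constants may now depend on $J$. Put $T_s=\Gamma^sT_0$, where the constant $\Gamma$ and then the polynomial $T_0$ will be chosen later.

Write $\chi_S=\bigotimes_{v\in S}\chi(\sigma_v)$. A *triple* is $i=(V,S,u)$ with $S\subset V$ and $u\in V\setminus S$. Its *order* is $|S|$ and its instance is $G[V]$.

Let $r_V=(1+o(1))\bar d/n$ be the expected number of constraints of $G[V]$ containing two given variables of $V$. Define
$$f_i=\Big(\chi(\sigma_u)+\kappa r_V\sum_{v\in V\setminus(S\cup\{u\})}\chi(\sigma_v)\Big)\otimes\chi_S .$$
The sum is included so that the linear term of the recursion will have mean zero.

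If $\bar f$ is the average of $f_{(V,S,v)}$ over $v\in V\setminus S$, then
$$\chi_{S\cup\{v\}}=\frac{f_{(V,S,v)}-\bar f}{1-\kappa r_V}+\frac{\bar f}{1+\kappa r_V(|V\setminus S|-1)} .\tag{6}$$

To *split* a nonempty set $U\subseteq V$, choose $u\in U$ uniformly and put $S=U\setminus\{u\}$. With probability $1/2$, replace $u$ by a uniform element of $V\setminus S$. Output $(V,S,u)$. By (6), $\chi_U$ is a linear combination of the $f_i$, up to reordering tensor factors. Each coefficient has norm at most $C$ times the probability that the split outputs $i$.

The random *successor* of $i=(V,S,u)$ is generated as follows. Put $V'=V\setminus\{u\}$.

1. Choose $v\in V'\setminus S$ uniformly. Let $Y$ consist of $v$ and the neighbours of $u$ in $G[V]$.
2. Choose a uniform subset $R\subseteq Y$.
3. With equal probabilities, let $U=(S\setminus Y)\cup R$ or $U=R$.
4. Split $U$ inside $V'$. If $U$ is empty, there is no successor.

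Write $P(i')$ for the probability of the successor $i'$.

We now define distributions $\pi_i^s$. If $s=0$ or $|S|\ge J$, which we call the *terminal* case, take $D=S$. Otherwise take $D=\{u\}\cup D'$, where $D'\sim\pi_{i'}^{s-1}$ for a random successor $i'$, and $D'=\emptyset$ if there is none.

Let $\Phi_i^s$ be $\Phi(f_i)$ for the instance $G[V]$, the distribution $\pi_i^s$ and the time $T_s$. All these definitions commute with relabelling variables. So inside expectations we may average over all sets $S$ of a given size.

On tame instances, successors of nonterminal triples have order at most $J+kC_0\log n$. We show by induction on $s\le s_*$ that every triple of order $j$ in this range, with $|V|\ge n-s_*+s$, satisfies
$$\mathbb E[\Phi_i^s;\ G[V]\text{ tame}]\le C_1\rho^s\varepsilon^j+C_2^s\xi,\qquad\xi=n^{C_3}T_0^{-1/2}.\tag{7}$$
The constants $C_1,C_2,C_3$ will not depend on $T_0$.

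### 5.2 The terminal case

Let $H=G[V]$ be tame with $Z_H>0$. The coefficients defining $f_i$ have bounded sum, so Lemma 8 gives
$$\operatorname{avg}_S\mu_H|\mathsf P_{N_L(S)}f_i|^2\le C(2\varepsilon^2)^j+Cq^j\eta_H/Z_H .\tag{8}$$
In the terminal case the chain is a projection, so
$$\Phi_i^s\le w|\mathsf P_{N_L(S)}f_i|^2+Cq^jZ_H/T_0 .$$
Now (7) follows from (1), (8), Lemma 6 and the choice of $J$.

### 5.3 Removing one variable

Suppose $s\ge1$ and $j<J$. Put $H=G[V]$, $H'=G[V']$ and $w'=w_{H'}$. Assume $H$ is tame and $Z_H>0$.

Let $W$ be the product of the weights at $u$. Let $\Delta$ be the number of ports of $u$, and $B_p$ the matrix linking $u$ to port $p$. We write $C_\Delta$ for quantities bounded by $C^{\Delta+1}$; these have bounded moments. The symbols $h_{i'},\mathcal E_{i'},\Phi_{i'}$ refer to successors at level $s-1$. They depend only on $H'$, which is independent of the constraints at $u$.

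**Expansion.** Average over $\sigma_u$ and write
$$\operatorname{avg}_{\sigma_u}(W\tilde f_i)=f^{(1)}+f^{(2)}+f^{(3)}-\mu_H(f_i).$$
Here
$$f^{(1)}=\Big(\sum_{p:\,v_p\notin S}B_p\chi(\sigma_{v_p})+\kappa r_V\sum_{v\in V'\setminus S}\chi(\sigma_v)\Big)\otimes\chi_S,$$
$$f^{(2)}=\operatorname{avg}_{\sigma_u}(Wf_i)-f^{(1)},\qquad f^{(3)}=-\mu_H(f_i)\,(\operatorname{avg}_{\sigma_u}W-1).$$

Regard the sum over $v$ in $f_i$ as a bounded multiple of an average over $v\in V'\setminus S$. Then $f^{(2)}$ is an average over $v$ of functions of the form (function of $\sigma_Y$)$\,\otimes\,\chi_{S\setminus Y}$. Expanding in the coordinates of $Y$ gives terms $\chi_{(S\setminus Y)\cup R}$ with $R\subseteq Y$ and coefficients of norm at most $C_\Delta$.

Say that there is a *collision* unless $v$ and the ports lie at distinct variables outside $S$. A collision has probability $O(1/n)$. Without a collision, (A1) shows that $f^{(1)}$ accounts for all terms with $|R|\le1$. So $f^{(2)}$ then has only terms with $|R|\ge2$.

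Similarly, $\operatorname{avg}_{\sigma_u}W-1$ expands into terms $\chi_R$, where $R$ is a set of neighbours of $u$. These have $|R|\ge2$ unless two ports coincide.

Now apply (6) in $V'$, splitting each term. In $f^{(1)}$ we keep the set $S$, a choice that the split makes with probability at least $1/J$. Up to an additive constant, this writes
$$f^{(m)}=\sum_{i'}a_{i'}^{(m)}f_{i'},\qquad\|a_{i'}^{(m)}\|\le C_\Delta P(i'),$$
where the $a_{i'}^{(m)}$ are linear maps. In the bound for $a_{i'}^{(m)}$, we need count only those outcomes of the successor rule that correspond to terms of $f^{(m)}$.

Put $a_{i'}=\sum_ma_{i'}^{(m)}$. Since $\operatorname{avg}_{\sigma_u}(W\tilde f_i)$ has $w'$-mean zero, it equals $\sum a_{i'}\tilde f_{i'}$. Define
$$X=\sum_{i'}a_{i'}h_{i'},\qquad\Xi=\sum_{i'}\frac{\|a_{i'}\|^2}{P(i')}\Phi_{i'} .$$
Define $X_m$ and $\Xi_m$ likewise from $a^{(m)}$. Cauchy–Schwarz gives
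$$w'|X_m|^2\le\Xi_m,\qquad\Xi\le3(\Xi_1+\Xi_2+\Xi_3).\tag{9}$$

**The one-step inequality.** Let $\mathcal C$ be the event that two ports are within distance $2L$ in $H'$. Take $A$ from Lemma 7. There is $\zeta\in[1,C]$, equal to $1+o(1)$ outside $\mathcal C$, such that every bounded $\varphi\ge0$ not depending on $\sigma_A$ satisfies
$$w'(\varphi)\le\zeta w(\varphi)+C\eta_{H'}.\tag{10}$$
This holds because $w(\varphi)=w'(z\varphi)$. We claim that
$$\Phi_i^s\le\zeta\big(w'|X|^2+\Xi/\Gamma\big)+CT_s\eta_{H'}+CZ_HT_0^{-1/2}.\tag{11}$$

Let $g=\mathsf R\tilde f_i$ at level $s$, and let $g'=\mathsf P_Ag$ in $H$. Conditional expectations are set to zero where undefined. Both functions are bounded. Every block of $\pi_i^s$ contains $A$, so $w|g-g'|^2\le\mathcal E(g)\le CZ_H/T_0$. Hence
$$\Phi_i^s\le w\langle\tilde f_i,g'\rangle+CZ_HT_0^{-1/2}.$$
Since $g'$ does not depend on $\sigma_u$, the expansion and (5) give
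$$w\langle\tilde f_i,g'\rangle=w'\langle X,g'\rangle+T_{s-1}\sum_{i'}\mathcal E_{i'}(a_{i'}h_{i'},g').\tag{12}$$

By (10), $w'|g'|^2\le\zeta w|g|^2+C\eta_{H'}$. Next fix $D'$, and let $g''=\mathsf P_{N_L(D'\cup\{u\})}g$ in $H$. This function does not depend on the spins in $A$, or on those in the block of $D'$ in $H'$. So the contribution of that block to $\mathcal E_{i'}(g')$, before weighting by its probability, is at most
$$w'|g'-g''|^2\le\zeta w|g'-g''|^2+C\eta_{H'}\le\zeta w|g-g''|^2+C\eta_{H'}.$$
By the definition of $\pi_i^s$, it follows that
$$\sum_{i'}P(i')\mathcal E_{i'}(g')\le\zeta\mathcal E(g)+C\eta_{H'}.$$

Cauchy–Schwarz now bounds (12) by
$$(\zeta w'|X|^2)^{1/2}\big(w|g|^2+C\eta_{H'}\big)^{1/2}+(\zeta\Xi/\Gamma)^{1/2}\big(T_s\mathcal E(g)+CT_s\eta_{H'}\big)^{1/2}.$$
Using $\sqrt{ab}\le(a+b)/2$ and $w|g|^2+T_s\mathcal E(g)=\Phi_i^s$ proves (11).

### 5.4 Taking expectations

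Put $b=C_1\rho^{s-1}$ and $\xi'=C_2^{s-1}\xi$. By induction, a successor of order $j'$ has
$$\mathbb E[\Phi_{i'};H'\text{ tame}]\le b\varepsilon^{j'}+\xi'.$$
The expectations we need are restricted to tame $H$ with $Z_H>0$. To use independence, we enlarge this event to the event that $H'$ is tame and $\Delta\le kC_0\log n$.

**The terms $\Xi_1$ and $\Xi_2$.** All successors in $f^{(1)}$ have order $j$, so $\mathbb E\Xi_1\le C(b\varepsilon^j+\xi')$.

Successors in $f^{(2)}$ have order at least $j+1$ if there is no collision. They always have order at least $j-1-m$, where $m$ is the number of ports in $S$. The constraints at $u$ with $l$ ports in $S$ have total intensity $O(n^{-l})$, so $\mathbb E[C_\Delta\varepsilon^{-2m}]=O(1)$. By Cauchy–Schwarz,
$$\mathbb E\Xi_2\le Cb\varepsilon^j(\varepsilon+\varepsilon^{-1}n^{-1/2})+C\xi'=o(b\varepsilon^j)+C\xi'.$$

**The term $\Xi_3$.** We have $\Xi_3\le|\mu_H(f_i)|^2\,\Xi'$. Here $\Xi'$ is $C_\Delta$ times the sum, over the nonconstant terms $\chi_R$ of $\operatorname{avg}_{\sigma_u}W-1$, of the mean of $\Phi_{i'}$ over splits of $R$.

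The quantity $\Xi'$ does not depend on $S$. Its successors have order at least $1$ unless two ports coincide, so $\mathbb E\Xi'\le Cb\varepsilon+C\xi'$. Also $\Xi'\le n^CZ_{H'}$.

Average over $S$ using (8), which also bounds $\operatorname{avg}_S|\mu_H(f_i)|^2$. By (10), $Z_{H'}\le CZ_H+\eta_{H'}$. Hence $\eta_HZ_{H'}/Z_H\le C\eta_H+\eta_{H'}$, and the second term of (8) contributes a negligible amount. Therefore
$$\mathbb E\Xi_3\le o(b\varepsilon^j)+C\xi'.$$

**The linear term $X_1$.** Condition on a tame $H'$, drop the restriction on $\Delta$, and write $\|\cdot\|$ for the norm of $L^2(w')$. For $v\in V'\setminus S$, put $h_v=h_{(V',S,v)}$, and let $\bar h$ be the average of these functions. Substituting $h$ for $f$ in (6) gives
$$\hat h_v=(1+o(1))(h_v-\bar h)+\frac{1+o(1)}{1+\kappa\bar d}\,\bar h,$$
where the $o(1)$ terms do not depend on $v$. Then
$$X_1=\sum_{p:\,v_p\notin S}B_p\hat h_{v_p}+\kappa r_V\sum_v\hat h_v .$$

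By (A3), the second sum is exactly minus the mean of the first. So $X_1$ is a centred sum over the Poisson process of constraints at $u$. Its second moment is the integral of the squared norm of one constraint's contribution. By (A3) again,
$$\begin{aligned}\mathbb E\|X_1\|^2&\le(1+o(1))\Big(\lambda\operatorname{avg}_v\|\hat h_v\|^2+\bar d(k-2)\kappa^2\|\operatorname{avg}_v\hat h_v\|^2\Big)\\&\le(1+o(1))\Big(\lambda\operatorname{avg}_v\|h_v-\bar h\|^2+\frac{\lambda+\kappa\bar d}{(1+\kappa\bar d)^2}\|\bar h\|^2\Big)\\&\le(\lambda_1+o(1))\operatorname{avg}_v\|h_v\|^2 .\end{aligned}$$
We used $(k-2)\kappa\le1$, and $(\lambda+x)/(1+2x)\le\lambda_1$ for $x\ge0$.

The event $\mathcal C$ contributes only $o(1)\operatorname{avg}_v\|h_v\|^2$ to this expectation. To see this, use
$$\|X_1\|^2\le C(\Delta+1)\Big(\sum_{p:\,v_p\notin S}\|\hat h_{v_p}\|^2+\operatorname{avg}_v\|\hat h_v\|^2\Big)$$
and the Mecke formula. Even given a port at a specified variable, $\mathcal C$ has probability $O(n^{-0.9})$, because all $2L$-balls have at most $n^{0.1}$ variables.

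Since $\|h_v\|^2\le\Phi_{(V',S,v)}$, averaging over $H'$ gives
$$\mathbb E[\zeta w'|X_1|^2]\le(\lambda_1+o(1))(b\varepsilon^j+\xi').$$

**Conclusion.** Insert these bounds and (9) into (11). For any fixed $\delta>0$,
$$\mathbb E[\Phi_i^s;H\text{ tame}]\le\big((1+\delta)\lambda_1+C/\Gamma+o(1)\big)b\varepsilon^j+C_\delta\xi' .$$
Here $C$ does not depend on $\Gamma$. The term $T_s\eta_{H'}$ is absorbed by Lemma 6, because $T_s$ is polynomial. Choose $\delta$ small and $\Gamma$ large so that the bracket is at most $\rho$, and take $C_2\ge C_\delta$. This proves (7).

Now choose $T_0$ to be a power of $n$ with $C_2^{s_*}\xi\le n^{-K'}$, and put $T=T_{s_*}$. Given $k$ variables, choose a uniform nonempty subset of them and split it inside $[n]$. Call the resulting triple $i$, with law $P$, and draw $D\sim\pi_i^{s_*}$. On a tame instance $|D|=O(\log n)$.

We have $\tilde\varphi=\sum a_i\tilde f_i$ with $\|a_i\|\le CP(i)$, and $\mathcal E=\sum P(i)\mathcal E_i$. Applying (5) to each $f_i$, against $\mathsf R\tilde\varphi$, gives
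$$\Phi(\varphi)\le C\Big(\sum_iP(i)\Phi_i^{s_*}\Big)^{1/2}\Phi(\varphi)^{1/2}.$$
Proposition 10 now follows from (7). ∎

## 6. Sampling and annealing

**Proof of Theorem 1.** Start from a uniform assignment, and insert the constraints in random order.

To insert $e$ into the current instance $H$, put $\varphi=\psi_e/(2\max\psi_e)$. Take $\mathsf R$ from Proposition 10 for $H$ and the variables of $e$. Accept the current $\sigma$ with probability $\varphi(\sigma)$. On rejection, apply $\mathsf R$ and try again, at most $n$ times.

Each block update takes polynomial time. By (★), we can enumerate the spins at the $O(\log n)$ non-forest edges and use dynamic programming on the remaining forest. Truncating each geometric run at $nT$ steps causes negligible error.

Suppose $\sigma\sim\mu_H$. Conditional on acceptance, its law is $\mu_{H+e}$. After a rejection and an application of $\mathsf R$, its density with respect to $\mu_H$ is $(1-\mathsf R\varphi)/(1-\mu_H(\varphi))$. This law is within total variation distance $(\Phi(\varphi)/Z_H)^{1/2}$ of $\mu_H$. So if $e$ is not a drop, its insertion adds error at most
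$$n(\Phi(\varphi)/Z_H)^{1/2}+e^{-\Omega(n)}.$$

Whp $G$ is tame, satisfies (★), has $O(n)$ constraints, and has $Z_G\ge1/n$, the last by Lemma 9(b). Put $M=K+4$. Call the order bad if any of the following occurs:

- $\min_tZ_{G_t}<n^{-M}$;
- there is a drop;
- the sum of $\Phi(\varphi)$ over all insertions exceeds $n^{M-K'}$.

The probability that $G$ has the properties above and the order is bad is $O(n^{1-M})$. For the first item, (1) shows that $e^{-Ct}Z_{G_t}$ is a supermartingale, so it rises from below $n^{-M}$ to order $1/n$ with probability $O(n^{1-M})$. For the second, use Lemma 9(a). For the third, use the Mecke formula, Proposition 10 for $G_t$, and Markov's inequality.

Hence, whp over $G$, the order is bad with conditional probability at most $n^{-K-1}$. For large $K'$, the insertion errors of a good order sum to at most $n^{-K-1}$. ∎

**Proof of Theorem 2.** We first compare block updates with single-site updates, by the cut-width argument of [6, 18].

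Order the variables of a block by a depth-first traversal of the forest in (★). The forest edges crossing any prefix are incident with one path from a root. By Lemma 4(b) and (★), only $O(\log n)$ constraints contain block variables on both sides of the prefix. Exchanging that prefix between two assignments therefore changes the product of their weights by a factor at most $n^C$.

Move between two independent samples of the block one variable at a time, and apply Cauchy–Schwarz. This bounds the block's expected conditional variance by
$$n^C\sum_{v,a}\mu\big((g(\sigma)-g(\sigma^{v\to a}))^2\big).$$
Single-site transition probabilities are at least $n^{-C}$, and deleting one constraint changes probabilities by a bounded factor. So for $H=G-e$ with weights $1-t+t\psi$, the form in Proposition 10 satisfies
$$\mathcal E(g)/Z_H\le n^C\mathcal D_t(g),$$
where $\mathcal D_t$ is the Glauber Dirichlet form of $\mu_t$.

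The partition function of $\mu_t$ equals $\mathbb E[Z_{G_t}\mid G]$. By Lemma 9(b), whp it is at least $1/(2n)$ for all $t$.

Differentiate $\mu_t(g)$ one constraint at a time. The constraint $e$ contributes
$$\frac{\operatorname{Cov}_{\mu_H}(\psi_e,g)}{\mu_H(1-t+t\psi_e)^2},\qquad H=G-e .$$
Let $\Phi_{e,t}$ be $\Phi(\psi_e)$ on this instance. By (5), for $|g|\le1$,
$$\Big|\frac d{dt}\mu_t(g)\Big|\le C\sum_{e\in G}(n\Phi_{e,t})^{1/2}\big(1+Tn^C\mathcal D_t(g)\big)^{1/2}.$$

By the Mecke formula and Proposition 10, whp $\int_0^1\sum_e\Phi_{e,t}\,dt\le n^{2-K'}$. On a time interval of length $1/n$, the forms $\mathcal D_t$ agree up to a bounded factor. So for large $K'$, whp, for all $i$ and all $|g|\le1$,
$$|\mu_{i/n}(g)-\mu_{(i-1)/n}(g)|\le n^{-K-2}\big(1+Tn^C\mathcal D_{i/n}(g)\big)^{1/2}.$$

Let $\mathsf G$ be the Glauber kernel of $\mu_{i/n}$, and take $g=\mathsf G^Ng_0$ with $|g_0|\le1$. Since $\mathsf G$ is positive semidefinite, $\mathcal D_{i/n}(g)\le1/N$. For $N\ge Tn^C$ we get
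$$\|\mu_{(i-1)/n}\mathsf G^N-\mu_{i/n}\|_{TV}\le n^{-K-2}.$$
Sum over $i$. ∎

## 7. Connectivity

In the *doubly planted* model at time $t$, the assignments $\sigma,\tau$ are independent and uniform. Given them, the instance is Poisson with intensity $t\psi_e(\sigma)\psi_e(\tau)\Lambda$. When no time is mentioned, $t=1$.

By (A1), the local limit of this model is the Poisson$(td)$ tree carrying two independent broadcasts. We use the standard law of large numbers for statistics of balls of fixed radius.

### 7.1 A path of near-solutions

**Lemma 11.** *For every $\delta>0$ there are a constant $m$ and coupled triples $(H^i,\sigma^i,\tau^i)$, $0\le i\le m$, with the following properties. Each triple is doubly planted, and*
$$(H^m,\sigma^m,\tau^m)=(H^0,\tau^0,\sigma^0).$$
*Whp, for all $i\ge1$, we have $|H^i\triangle H^0|\le\delta n$, and $\sigma^{i-1},\sigma^i$ differ in at most $\delta n$ places.*

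*Proof.* **The process.** Fix constants $\ell,M$ and $M_0>\max\psi^2$. Start with no constraints and uniform $\sigma,\tau$. Candidate constraints arrive at rate $M_0\Lambda$ during $[0,1]$.

When $e$ arrives, check in the current instance whether the $\ell$-balls of its variables are disjoint trees, with $|N_{\ell+1}(v)|\le M$ for each $v\in e$. If so, let $A$ be the union of their interiors. Otherwise let $A=\emptyset$.

Resample $(\sigma_A,\tau_A)$ from its conditional law in the time-$t$ doubly planted model, given the instance and all other spins. Then accept $e$ with probability $\psi_e(\sigma)\psi_e(\tau)/M_0$.

The set $A$ does not depend on the spins, so resampling preserves the time-$t$ law. The acceptance step adds constraints at exactly the planted rate. The doubly planted laws therefore solve the forward equation of this process. So the state at each time $t$ is exactly doubly planted.

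The resampling law is the local Gibbs law tilted by $\exp(-t\int\psi_e(\sigma)\psi_e(\tau)\,d\Lambda)$. Call a state *balanced* if all pair frequencies are within $n^{-0.4}$ of $q^{-2}$. By (A1), in a balanced state, changing a bounded number of spins changes this tilt by a factor $1+o(1)$. At each time the state is balanced whp.

Generate the outcome for $e$ from one uniform number $U_e\in[0,1]$ by inverting its distribution function. List the outcomes with acceptance first, and otherwise lexicographically.

**The accepted constraints are nearly predetermined.** Let $H^\circ=\{e:U_e\le1/M_0\}$. If the $\ell$-ball of $v$ is a tree and $|N_{\ell+1}(v)|\le M$, let $\beta_v$ be the total variation distance from uniform of the local conditional law of $(\sigma_v,\tau_v)$. Otherwise put $\beta_v=1$.

In a balanced state, disagreements with $H^\circ$ occur at rate at most $C\sum_v\beta_v+o(n)$. For each $t$, the average of $\beta_v$ converges in probability to a limit that is at most
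$$C\,\mathbb E|F_\ell|+\mathbb P(\text{the tree has more than }M\text{ variables within depth }\ell+1).$$
Choose $\ell$ and then $M$ large. The number of disagreements differs from its integrated rate by a martingale of variance $O(n)$. So whp the final instance differs from $H^\circ$ in at most $\delta n/2$ constraints.

**Exchanging the two assignments.** Give each variable and each candidate an independent uniform label in $[m]$. All runs use the same candidates and the same numbers $U_e$.

In run $i$, exchange the two initial spins at variables with label at most $i$. For candidates with label at most $i$, exchange the roles of $\sigma$ and $\tau$ in the ordering of outcomes. Every run has the correct law, all runs share $H^\circ$, and run $m$ is the mirror image of run $0$.

Compare runs $i-1$ and $i$. Call a variable *infected* once its spins or its incident constraints have differed between them. Let $I_t$ count the infected variables, so that $I_0\le2n/m$ whp.

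Call $v$ *exposed* if it is infected, or if in one of the runs $|N_{\ell+1}(v)|\le M$ and $N_\ell(v)$ contains an infected variable. In the second case, $v$ is joined to an infected variable by a path of length at most $\ell$ whose variables have at most $M$ neighbours each. So at most $CI_t$ variables are exposed.

Each candidate infects a bounded number of variables. Suppose its label is not $i$, it has no exposed variable, and both states are balanced. Then the two runs see the same local data, and their outcomes agree with probability $1-o(1)$.

Thus $I_t$ has drift at most $C(I_t+n/m)$, up to an error whose integral has mean $o(n)$. Its martingale part has variance $O(n)$. Gronwall's inequality gives $I_1\le Cn/m$ whp, with $C$ independent of $m$. Take $m$ large. ∎

### 7.2 Repair

**Lemma 12.** *Assume (A5). If every subgraph of the factor graph of an instance has fewer than $25/24$ edges per node, then the instance is satisfiable and its solutions are $4k$-connected.*

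*Proof.* Use induction on the number of constraints. Ignore variables of degree at most one. We claim that what remains contains one of the following:

1. a constraint of degree at most one;
2. a path $e_1,x_1,e_2,x_2,e_3,x_3,e_4$ of nodes of degree two;
3. a component that is a cycle with two or three constraints.

Otherwise, suppress the nodes of degree two. This leaves a multigraph with $n'$ nodes and $m'\ge3n'/2$ edges, each hiding at most seven nodes. The unsuppressed graph has at most $8m'$ nodes, and its edges outnumber its nodes by $m'-n'\ge m'/3$. This contradicts the hypothesis.

In case 3 the component has at most $3k$ variables, and it is satisfiable by (A1) and (A4).

In cases 1 and 2, remove the listed constraints and their variables, except for the at most two variables that attach them to the rest. For any two assignments to the attachment variables, some assignment to the removed variables is compatible with both. In case 1 this is (A5). In case 2, apply (A5) to $e_1$ and $e_4$, and then (A4) to $e_2$ and $e_3$.

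So every solution of the smaller instance extends. Every path of solutions also lifts. Before each step, reset the removed variables to be compatible with both ends of the step. At the end, reset them to their target values. ∎

Fix $R,M\ge1$. A variable $v$ is *free* for an assignment $\sigma$ if both of the following hold:

- its $R$-ball is a tree with at most $M$ variables;
- for every $a\in[q]$, we can modify $\sigma$ on the ball's interior so that $\sigma_v=a$ and all constraints of the ball are satisfied.

Let $\operatorname{bad}(\sigma)$ consist of the variables that are not free and the variables of violated constraints.

**Lemma 13.** *There is $C_4$, independent of $R$ and $M$, with the following property. Suppose an instance satisfies Lemma 4(a), and $X_0\supseteq\operatorname{bad}(\sigma)$ has size at most $e^{-C_4R}n$. Then:*

*(a) some solution agrees with $\sigma$ outside $N_R(X)$, for a set $X$ with $|X|\le CR|X_0|$;*

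*(b) any two solutions that agree with $\sigma$ outside $X_0$ are $b$-connected, where $b=k\max(4,M)$.*

*Proof.* Grow a set of nodes, starting from $X_0$. In each round, run a breadth-first search from the current set to depth $2R+2$. If it finds a non-forest edge not inside the set, add the search paths to both ends of that edge. Then add all variables of the added constraints.

A round adds at most $CR$ nodes. It increases the number of induced edges minus the number of nodes by at least one. After $2|X_0|$ rounds we would have $a\le CR|X_0|$ nodes and at least $a+|X_0|$ edges. For large $C_4$ this contradicts Lemma 4(a), so the process stops earlier.

Let $X$ be the final set of variables. By Lemma 4(a) again, the instance induced on $X$ satisfies the hypothesis of Lemma 12.

Every other constraint $e$ that meets $X$ does so in a single variable $x$. Below each other variable $v$ of $e$ hangs a tree of depth $R$. Call $e$ together with these trees a *branch*. Its *movable* variables are those at depth less than $R$ in these trees.

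Because the process has stopped, the branches are disjoint outside $X$, and every constraint containing a movable variable lies in its branch. Each such $v$ is free, so a branch has at most $kM$ movable variables.

For any two values of $x$, we can set the movable variables so that the branch is satisfied with both values. To do this, choose the spins on $e\setminus\{x\}$ by (A5), and then use freeness.

For (a), choose a solution on $X$ and extend it over the branches. All other constraints are unchanged and satisfied.

For (b), join the restrictions to $X$ by Lemma 12. Before each step, reset the branches one at a time to be compatible with both ends of the step. Finally, reset each branch to its target. ∎

### 7.3 Proof of Theorem 3

We first work in the doubly planted model. Take the coupling of Lemma 11, and regard every $\sigma^i$ as an assignment for $H^0$. Whp $H^0$ satisfies Lemma 4(a).

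Also whp $\sum_v|N_R(v)|^2\le e^{C_5R}n$, with $C_5$ independent of $R$. By Cauchy–Schwarz, every set $X$ then satisfies
$$|N_R(X)|\le(e^{C_5R}|X|n)^{1/2}.\tag{13}$$

Fix $C_6$ much larger than $C_4$ and $C_5$. In $H^i$, the limiting fraction of variables that are not free for $\sigma^i$ is at most
$$\mathbb P(|F_R|\ge1/q)+\mathbb P(\text{the tree has more than }M\text{ variables within depth }R).$$
Indeed, if $|F_R|<1/q$, every root spin has positive conditional probability.

By Lemma 5, the first term decays faster than every exponential in $R$. Choose $R$ and then $M$ so that the sum is less than $e^{-C_6R}/2$.

Passing from $H^i$ to $H^0$ can create bad variables only within distance $R$ of the constraints in $H^i\triangle H^0$. By (13), for a sufficiently small $\delta\le e^{-C_6R}$, whp $|\operatorname{bad}(\sigma^i)|\le e^{-C_6R}n$ for all $i$.

By Lemma 13(a) and (13), each $\sigma^i$ is within distance $e^{-C_4R}n/4$ of a solution $\hat\sigma^i$ of $H^0$. At the ends take $\hat\sigma^0=\sigma^0$ and $\hat\sigma^m=\tau^0$, which are already solutions.

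Apply Lemma 13(b) to $\sigma^i$. Let $X_0$ consist of $\operatorname{bad}(\sigma^i)$ and the variables where $\hat\sigma^{i-1}$ or $\hat\sigma^i$ differs from $\sigma^i$. This shows that $\hat\sigma^{i-1}$ and $\hat\sigma^i$ are $b$-connected. Hence the two planted solutions are $b$-connected whp.

It remains to transfer this to $G$. Let $\mathcal B$ be the event that $\sigma$ and $\tau$ are not $b$-connected. Let $\mathbb P^*$ be the doubly planted law, so that $\mathbb P^*(\mathcal B)=o(1)$.

Draw $\sigma,\tau$ independently from $\mu_G$. For fixed $\delta'>0$,
$$\mathbb P(\mathcal B,\ Z_G\ge\delta',\ \omega\le\omega_0)\le\delta'^{-2}\operatorname{avg}_{\sigma,\tau}\big[\mathcal L_1\,\mathbb P^*(\mathcal B\mid\sigma,\tau);\ \omega\le\omega_0\big].$$
The right side is $o(1)$, by Hölder's inequality and (3). By (4) and Lemma 6, $\mathbb P(Z_G\ge\delta',\ \omega>\omega_0)=o(1)$. Letting $\delta'\to0$ and using Lemma 9(b) gives $\mathbb P(\mathcal B)=o(1)$.

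So whp the squares of the measures of the $b$-connected classes sum to $1-o(1)$. The largest class has measure at least this sum. ∎
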